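# Convexity of weakly regular surfaces below Borisov's exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a universal exponent $\alpha_0<2/3$ with the following property. If $\alpha>\alpha_0$, then a $C^{1,\alpha}$ isometric embedding into $\mathbb R^3$ of a surface with nonnegative distributional Gaussian curvature has locally bounded extrinsic curvature. Its image is convex when the surface is complete and not flat. Thus $2/3$ is not the rigidity threshold, even for the round sphere. The main step is a chain rule for the very weak Hessian determinant, in a range of exponents where the chain rule for general Jacobians is false.

## 1. Introduction

### 1.1. Background

By the Nash–Kuiper theorem, the round sphere has non-convex $C^1$ isometric embeddings into $\mathbb R^3$. Flexibility of this kind persists in $C^{1,\alpha}$ for $\alpha<1/3$ [CHI]. Borisov [B] proved that positively curved spheres are rigid for $\alpha>2/3$, and Conti, De Lellis and Székelyhidi [CDS] derived this from a degree formula for the Gauss map. The threshold is conjectured to be $1/2$; see [G, DI].

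Borisov's theorem has since been extended in several directions.

- Pakzad [P] treated $C^{1,\alpha}$ metrics of nonnegative distributional curvature, for $\alpha>2/3$.
- De Lellis and Pakzad [DP] treated flat metrics in the little Hölder class $c^{1,2/3}$.
- Newell and Nguyen [NN] proved convexity for smooth metrics and embeddings in $C^1\cap W^{1+2/3,3}$.

None of these classes contains $C^{1,2/3}$.

There is a reason why these results stop at $2/3$. They rest on a chain rule that holds for Jacobians of arbitrary planar maps, and that rule fails below $2/3$. Indeed, for $1/2<\alpha<2/3$, projecting the Heisenberg fillings of Wenger and Young [WY] to the plane gives $C^{0,\alpha}$ maps with zero Jacobian and nonzero degree. (Rigidity for $\alpha>1/2$ was claimed in the preprint [Z]. That claim rests on its Proposition 1.3, which these maps contradict.)

We pass below $2/3$ by using that the Gauss map of a graph comes from a *gradient*. The failure of the chain rule is measured by a distribution $\mathfrak D$, analogous to the Duchon–Robert energy defect for the Euler equations. If $\mathfrak D$ could be nonzero for $\alpha$ arbitrarily close to $2/3$, a blow-up would make it asymptotically equal to $1$. We show that this forces a part of the limit graph to be smooth and compressed along certain curves. A separate estimate shows that these curves cannot be compressed.

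### 1.2. Main results

Let $g$ be a $C^1$ metric and $\theta^1,\theta^2$ an oriented orthonormal $C^1$ coframe. The continuous connection form $\omega$ is determined by
$$d\theta^1=\omega\wedge\theta^2,\qquad d\theta^2=-\omega\wedge\theta^1. \tag{1.1}$$
The *distributional Gaussian curvature* is given by $\kappa_g\,\theta^1\wedge\theta^2=-d\omega$. It is the limit of the curvatures of any smooth metrics converging to $g$ in $C^1$.

A $C^1$ surface with Gauss map $\vec n$ has *bounded extrinsic curvature* if the sums $\sum_i\mathcal H^2(\vec n(F_i))$, over finite disjoint families of closed sets, are bounded. Its *positive* and *negative curvatures* are the restrictions of the resulting measure to the elliptic and hyperbolic points. It has *nonnegative curvature* if its negative curvature vanishes [Po, pp. 590–611].

**Theorem 1.** *There is a universal $\alpha_0\in[13/20,2/3)$ such that the following holds for $\alpha>\alpha_0$. Let $g$ be a $C^{1,5/8}$ metric on an open set $\Omega\subset\mathbb R^2$ with $\kappa_g\ge0$, and let $u\in C^{1,\alpha}(\Omega,\mathbb R^3)$ be an isometric embedding. Then every surface $S'\Subset u(\Omega)$ has bounded extrinsic curvature and nonnegative curvature. If $\kappa_g\neq0$, some such $S'$ has nonzero positive curvature.*

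Since $\alpha_0>5/8$, this contains [P, Theorem 1].

**Corollary 2.** *Let $\alpha>\alpha_0$, and let $(\Sigma,g)$ be a complete connected surface without boundary, with $g\in C^{1,5/8}$, $\kappa_g\ge0$ and $\kappa_g\ne0$. The image of any $C^{1,\alpha}$ isometric embedding of $\Sigma$ into $\mathbb R^3$ is a closed or an unbounded convex surface. If $\Sigma$ is compact, any two such images are congruent.*

Both statements follow from a result on the very weak Hessian determinant
$$\mathcal Det\,D^2v=-\tfrac12\operatorname{curl}\operatorname{curl}(\nabla v\otimes\nabla v).$$
We write $\mathcal C^{-s}=B^{-s}_{\infty,\infty}$, and $v_\varepsilon$ for a mollification of $v$.

**Theorem 3.** *There is a universal $\alpha_0\in[13/20,2/3)$ such that the following holds for $\alpha>\alpha_0$. If $v\in C^{1,\alpha}(\Omega)$ and $f=\mathcal Det\,D^2v\in\mathcal C^{-3/8}_{\rm loc}(\Omega)$, then for every $\phi\in C^\infty(\mathbb R^2)$*
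$$\phi(\nabla v_\varepsilon)\det\nabla^2v_\varepsilon\longrightarrow\phi(\nabla v)\,f\quad\text{in }\mathcal D'(\Omega).$$

No sign is assumed on $f$.

**Remark 1.1.** We do not reach the conjectured range $\alpha>1/2$. The exponent $\alpha_0$ comes from a compactness argument, and we have no numerical lower bound for $2/3-\alpha_0$. The numbers $5/8$ and $3/8$ are chosen for convenience.

Section 2 introduces the defect, and Section 3 studies level sets of $\partial_xv$ under a bound on it. Theorem 3 is proved in Section 4. Sections 5 and 6 deduce Theorem 1, following [CDS, P, NN].

## 2. Properties of the very weak Hessian below the exponent 2/3

From now on $13/20\le\alpha<2/3$. We write
$$z=(x,y),\qquad q=v_x,\qquad m=v_y,\qquad f=\mathcal Det\,D^2v,\qquad A(\psi)=|\{\psi\ne0\}|.$$

We recall some standard facts; see [RS] and [H, §4]. Let $\varphi^r_z=r^{-2}\varphi((\cdot-z)/r)$, where $r\le1$ and $\varphi$ ranges over the unit ball of $C^2_c(B_1)$. For $0<s<1$, the space $\mathcal C^{-s}$ is characterized by $|T[\varphi_z^r]|\le Cr^{-s}$. Multiplication by $a\in C^{0,\gamma}$, $\gamma>s$, is continuous and local on $\mathcal C^{-s}$, and
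$$|((a-a(z))T)[\varphi^r_z]|\le Cr^{\gamma-s}. \tag{2.1}$$

Suppose that $s<5/8$, that $\psi$ has compact support, that $|\psi|\le M$, and that $|\psi(z)-\psi(z')|\le M(|z-z'|/r)^{5/8}$ with $r\le1$. Then $\|\psi(\cdot+z)-\psi\|_{L^1}\le2MA(\psi)\min\{1,(|z|/r)^{5/8}\}$. Duality with $W^{s,1}$ gives
$$|T[\psi]|\le C_s\|T\|_{\mathcal C^{-s}}Mr^{-s}A(\psi). \tag{2.2}$$

Let $v\in C^{1,\alpha}$, let $\phi=\phi(p_1,p_2)$ be smooth, and let $\partial_1\Phi=\phi$. Since $\alpha>1/2$, the limit
$$\mu_\phi:=\lim_{\varepsilon\to0}\phi(\nabla v_\varepsilon)\det\nabla^2v_\varepsilon=\partial_x(\Phi(\nabla v)m_y)-\partial_y(\Phi(\nabla v)m_x)$$
exists, and $\mu_1=f$. By scaling, $|\mu_\phi[\varphi^r_z]|\le Cr^{2\alpha-2}[\Phi(\nabla v)]_{\alpha;B_{2r}(z)}$. So if $\phi$ vanishes to order $k$ at $\nabla v(z)$, a suitable choice of $\Phi$ gives
$$|\mu_\phi[\varphi^r_z]|\le Cr^{(k+2)\alpha-2}. \tag{2.3}$$

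**Lemma 2.1.**

(i) *If $\mu_\phi\in\mathcal C^{-3/8}_{\rm loc}$ for one positive $\phi$, then $f\in\mathcal C^{-3/8}_{\rm loc}$.*

(ii) *If $f\in\mathcal C^{-3/8}_{\rm loc}$, then $\mathfrak D_i:=\mu_{p_i}-(\partial_iv)f$ belongs to $\mathcal C_{\rm loc}^{3\alpha-2}$, and for all smooth $\phi$*
$$\mu_\phi=\phi(\nabla v)f+\textstyle\sum_i\partial_i\phi(\nabla v)\,\mathfrak D_i. \tag{2.4}$$

*Proof.* For (i), apply (2.3) with $k=1$ to $1-\phi/\phi(\nabla v(z))$.

For (ii), put $\bar p=\nabla v(z)$. By (2.1),
$$\mathfrak D_i[\varphi_z^r]=\mu_{p_i-\bar p_i}[\varphi_z^r]+O(r^{\alpha-3/8}),$$
which is $O(r^{3\alpha-2})$ by (2.3). Now expand $\phi$ to first order at $\bar p$. By (2.1) and (2.3), the two sides of (2.4), applied to $\varphi^r_z$, differ by $O(r^{4\alpha-2}+r^{\alpha-3/8})$. So the mollifications of their difference tend to zero locally uniformly. ∎

Thus Theorem 3 asserts that $\mathfrak D_1=\mathfrak D_2=0$. By symmetry it suffices to study $\mathfrak D:=\mathfrak D_1$. This defect is odd in $v$. It is unchanged when $\sigma x^2/2$ is added to $v$, because $\mu_{p_1}$ and $qf$ both change by $\sigma xf+\sigma(q+\sigma x)m_y$.

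The gradient structure enters through $q_y=m_x$. For smooth $F$ it gives $\partial_yF(q)=F'(q)m_x$, and hence, by (2.4),
$$\partial_y^2F(q)=\partial_x\big(F'(q)m_y\big)-F''(q)f-F'''(q)\mathfrak D. \tag{2.5}$$

## 3. Level sets under a bound on the defect

In this section $v\in C^{1,\alpha}_{\rm loc}(\mathbb R^2)$ and $f\in\mathcal C^{-3/8}_{\rm loc}$.

### 3.1. Normalization and truncations

Define the pseudometric
$$d_{\lambda,b}(z,z')=\inf_\gamma\max\{\lambda^{-1}\operatorname{osc}_\gamma q,\ b^{-1}\operatorname{osc}_\gamma y\},$$
where $\gamma$ ranges over paths from $z$ to $z'$. For $K\ge1$, a *$K$-test function* is a compactly supported $\psi$ with $|\psi|\le1$ that is $K$-Lipschitz for $d_{1,1}$.

For example, let $\phi(c,y)$ be $K$-Lipschitz, bounded by $1$, and zero outside an open set $S$. Let $U$ be a bounded union of components of $\{(q,y)\in S\}$. Then $\phi(q,y)1_U$ is a $CK$-test function, as one sees by stopping a path when it first leaves $U$.

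**Definition.** Let $0<\eta\le1$. We call $v$ *$\eta$-normalized on a set $O$*, or just *normalized*, if the following hold.

- **(N1)** $|\mathfrak D[\psi]|\le2K^{1/16}A(\psi)$ for all $K$-test functions vanishing outside $O$.
- **(N2)** There is a Euclidean norm $|\cdot|_*$ such that $|y-y'|\le|z-z'|_*$ and $|q(z)-q(z')|\le|z-z'|_*^{5/8}$ when $|z-z'|_*\le1$. Moreover, $|f[\psi]|\le\eta r^{-3/8}A(\psi)$ for $r\le1$ and all compactly supported $\psi$ with $|\psi|\le1$ and $|\psi(z)-\psi(z')|\le(|z-z'|_*/r)^{5/8}$.

In particular, $|f[\psi]|\le C\eta K^{3/5}A(\psi)$ for $K$-test functions.

For $a\ne0$ and $0<\ell\le1$, consider the change
$$v(x,y)\ \longmapsto\ \frac{v(x_0+ax+sy,\ y_0+\ell^{8/5}y)-cax}{a\ell}. \tag{3.1}$$
It replaces $q,\mathfrak D,f$ by $(q-c)/\ell$, $\ell^{1/5}\mathfrak D$, $\ell^{6/5}f$, composed with the affine map. It preserves $\eta$-normalization: the constant in (N1) is multiplied by $\ell^{1/5-1/10}$, and (N2) holds for the norm $\ell^{-8/5}|\cdot|_*$ with constant $\ell^{6/5-3/5}\eta$.

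For $W\subset\mathbb R^2$, let $W_y=\{x:(x,y)\in W\}$ and $\operatorname{wd}W=\sup_y|W_y|$. The *hull* $\widehat W$ is the set whose slices are the convex hulls of the $W_y$.

Let $I$ be a bounded open interval and $J$ a compact interval. A *truncation with range $I$ over $J$* is a continuous map $\tilde q:\mathbb R\times J\to\bar I$ whose *body* $U=\{\tilde q\in I\}$ is bounded and which equals $q$ on $U$. The body is then a union of components of $\{q\in I\}$ in the strip.

A truncation is a *front* if its constant values for $x\ll0$ and $x\gg0$ differ. A front is *connected* if its body is. Clamping to a smaller range and restricting to a smaller strip preserve both truncations and fronts.

**Lemma 3.1.**

(i) *Every bounded component $U$ of $\{q\in I\}$ in $\mathbb R\times J$ is the body of a truncation $q_U$.*

(ii) *If a truncation takes the two endpoint values of $I$ at $z_1$ and $z_2$, then so does $q_U$ for some component $U$ of its body. In particular, the body of a front contains the body of a connected front.*

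(iii) *Let $p$ be continuous on $\mathbb R\times[y_-,y_+]$, with $p\le c$ on a path-connected subset $W$. Let $z=(x_0,y_0)\in\widehat W$ and $p(z)>c$. Then in one of the strips $\mathbb R\times[y_0,y_+]$ and $\mathbb R\times[y_-,y_0]$, the component of $\{p>c\}$ containing $z$ lies in $\widehat W$ and misses the side opposite to $z$.*

*Proof.* (i) The map into $\mathbb R/|I|\mathbb Z$ that equals $q$ on $U$ and $\inf I$ elsewhere is continuous. Lift it to $\mathbb R$ so that it equals $q$ on $U$. The lift has connected image, so it takes values in $\bar I$.

(ii) Count with sign the complete crossings of $I$ along $[z_1,z_2]$. There are finitely many, each lies in one component, and the total is $\pm1$. So some component has a nonzero total.

(iii) Join, within $W$, two points of height $y_0$ on opposite sides of $z$. Some subarc has endpoints of the same kind and otherwise lies in one open half-plane, say the upper one. Close it with a lower semicircle. The resulting loop winds around $z$, hence around every point of the component of $z$ in the upper strip. Every such point has points of the arc to its left, to its right, and strictly above it. ∎

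### 3.2. Widths and tails

Write $\Delta_\tau h(y)=h(y+\tau)-2h(y)+h(y-\tau)$.

**Lemma 3.2.** *Let $\tilde q$ be a truncation on whose body $v$ is normalized. Let $F'\in C^\infty_c(I)$, and put $\mathfrak m(y)=\int_{-R}^RF(\tilde q)\,dx$ with $R$ large. For $\chi\in C_c^\infty(J^\circ)$,*
$$\int\chi''\mathfrak m\,dy=-\mathfrak D[\chi F'''(\tilde q)]-f[\chi F''(\tilde q)]. \tag{3.2}$$
*For $\tau\le1$ and $[y-\tau,y+\tau]\subset J$,*
$$|\Delta_\tau\mathfrak m(y)|\le C\|F'\|_{C^3}\int_{y-\tau}^{y+\tau}|\{x:\tilde q(x,t)\in\operatorname{supp}F'\}|\,dt. \tag{3.3}$$

*Proof.* Near each point, $F(\tilde q)$ is either $F(q)$ or a constant. So (2.5) holds with $\tilde q$ in place of $q$, and integration gives (3.2). By approximation we may take $\chi=(\tau-|\cdot-y|)_+$. The two functions on the right of (3.2) are then $C\|F'\|_{C^3}\tau$ times $\tau^{-1}$-test functions, and (3.3) follows. ∎

**Lemma 3.3.** *Let $k\ge1$ be an integer. Let $p$ be $q$, or a truncation whose range contains $(c,c+k)$. Let $B$ be a bounded union of components of $\{p>c\}$ in $\mathbb R\times[y_0,y_1]$ that misses the line $y=y_1$. Suppose that $v$ is normalized on $B\cap\{p<c+k\}$. Then for every $\tau\le1$,*
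$$|(B\cap\{p\ge c+k\})_{y_0}|\le e^{(y_1-y_0)/\tau}(C\tau)^k\operatorname{wd}(B\cap\{p<c+1\}).$$
*The same holds for sublevel sets, and with the direction of $y$ reversed.*

*Proof.* The function equal to $\min\{p,c+k\}$ on $B$ and to $c$ elsewhere is a truncation over $[y_0,y_1+2]$. For $0\le j<k$, let $F_j$ be a translate of a fixed smooth step from $0$ to $1$, with $\operatorname{supp}F_j'\subset(c+j,c+j+1)$. The corresponding functions $\mathfrak m_j$ vanish for $y\ge y_1$, so
$$\mathfrak m_j(y)=\sum_{i\ge1}i\,\Delta_\tau\mathfrak m_j(y+i\tau).$$
For $j\ge1$ the integrand in (3.3) is at most $\mathfrak m_{j-1}$. Hence $M_j=\sup_ye^{(y-y_0)/\tau}\mathfrak m_j(y)$ satisfies
$$M_j\le C\tau\sum_iie^{1-i}M_{j-1}\le C\tau M_{j-1}.$$
In the same way, $M_0\le C\tau e^{(y_1-y_0)/\tau}\operatorname{wd}(B\cap\{p<c+1\})$. The quantity to be estimated is at most $M_{k-1}$. ∎

**Lemma 3.4.** *Let $W\subset\mathbb R\times[-H,H]$ be bounded and path-connected, with $|q|\le H$ on $W$.*

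(i) *Suppose that $W$ lies in the body $U$ of a truncation with range $(-H-2,H+2)$ over $[-H-1,H+1]$, and that $v$ is normalized on $U$. Then $\operatorname{wd}\widehat W\le C_H|U|$.*

(ii) *Suppose that $v$ is normalized on $\widehat W$. Let $p$ be $q$, or a truncation over $[-H,H]$ whose body contains $W$ and whose range contains $(-H-k,H+k)$. Then for every $\tau\le1$,*
$$\operatorname{wd}(\widehat W\cap\{|p|\ge H+k\})\le4e^{2H/\tau}(C\tau)^k\operatorname{wd}\widehat W.$$

*Proof.* Part (ii) follows from Lemmas 3.1(iii) and 3.3.

For (i), take $0\le F\le1$ compactly supported in the range, with $F=1$ on $[-H-1,H+1]$. For $|y|\le H$, (3.3) gives $2\mathfrak m(y)\le\mathfrak m(y+\tau)+\mathfrak m(y-\tau)+C|U|$. Integrating over $\tau\in(0,1)$ gives $\mathfrak m(y)\le C|U|$. This bounds the width of $\{|\tilde q|\le H+1,\ |y|\le H\}$. The rest of $\widehat W$ is controlled by Lemmas 3.1(iii) and 3.3 with $k=\tau=1$. ∎

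### 3.3. Fronts are not compressed

A connected front is *standard* if $I=(-1,1)$, $J=[-1,1]$, its body $U$ lies in $[-1,1]^2$, and $v$ is normalized on $\widehat U$.

We will use an elementary fact. If $h$ is continuous on an interval and all its second differences are at most $M$ in absolute value, then $h$ is within $M$ of an affine function. To see this, subtract the interpolant at the endpoints, and take the widest second difference centered at a maximum of $|h|$.

**Lemma 3.5.** *Let $U$ be the body of a connected front with range $(c-\ell,c+\ell)$ over $[y_0-\ell^{8/5},y_0+\ell^{8/5}]$, where $\ell\le1$. Suppose that $v$ is normalized on $\widehat U$ and $\operatorname{wd}\widehat U\le a_0$. Then a change (3.1) with $a=Ca_0$ makes the front standard.*

*Proof.* We may assume that $\ell=1$ and that the front is low on the left. For a step $F$ from $0$ to $1$, the number $R-\mathfrak m(y)$ lies in the closure of $\widehat U_y$. By (3.3), it is within $Ca_0$ of an affine function of $y$. ∎

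Next we introduce the in-plane displacement $w$ of the von Kármán formulation; compare [LP].

Let $\tilde q$ be a front that is low on the left, with $|J|\le2$ and body $U\subset[-R,R]^2$. Let $v$ be $\eta$-normalized on $U$. In this discussion, constants may depend on $I,J,R$.

By (N2), $U$ contains a $|\cdot|_*$-ball of radius $1/C$. Hence $|z|\le C|z|_*$, and therefore $\|f\|_{\mathcal C^{-3/8}}\le C\eta$. Solve $\Delta\beta=-f$ near the square, with $\|\beta\|_{C^{1,5/8}}\le C\eta$. Then $\beta\,\mathrm{Id}-\frac12\nabla v\otimes\nabla v$ is Hölder continuous and its $\operatorname{curl}\operatorname{curl}$ vanishes. So there is $w\in C^1$ with
$$\operatorname{sym}\nabla w+\tfrac12\nabla v\otimes\nabla v=\beta\,\mathrm{Id},\qquad\|\beta\|_{C^1}\le C\eta. \tag{3.4}$$

Given any such pair $(w,\beta)$, put $\hat w=w_1-\int_0^x\beta$ and
$$\Xi(c,z)=\tfrac12c^2x-cv-\hat w,\qquad\text{so that}\qquad\Xi_x=\tfrac12(q-c)^2.$$
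For $G\in C_c^\infty(I)$, define
$$\Pi=\int G\,\Xi\,dc,\qquad\pi(t)=\tfrac12\int G(c)(t-c)^2dc,\qquad F(t)=\tfrac12\int G(c)(t-c)_+^2dc.$$
Let $\varrho$ equal $0$ where $\tilde q=\inf I$, $F(q)$ on $U$, and $\pi(q)$ where $\tilde q=\sup I$. Since $\Pi_x=\pi(q)$, the quantity
$$M(y)=\Pi(x_-,y)+\int_{x_-}^{x_+}(\pi(q)-\varrho)\,dx \tag{3.5}$$
does not depend on the choice of $[x_-,x_+]\supset U_y$.

**Lemma 3.6.** *For $\chi\in C_c^\infty(J^\circ)$,*
$$\Big|\int\chi''M\,dy-\mathfrak D[\chi G(\tilde q)]\Big|\le C_G\,\eta\|\chi''\|_{L^1},\qquad\text{and}\qquad|\Delta_\tau M|\le C_G(\tau+\eta). \tag{3.6}$$
*Suppose also that $\int_{\widehat U_y}q^2dx\le R$ for all $y$. Then, after subtracting an affine function of $y$ from $v$, we can choose $w$ with $|v|+|w_1|\le C$ on $\widehat U$.*

*Proof.* Let $\zeta(x)$ be a smooth step from $0$ to $1$ within $(-R,R)$. Then $M=\int(\zeta'\Pi+\zeta\pi(q)-\varrho)\,dx$. Locally $\varrho$ is one of $0,F(q),\pi(q)$, so (2.5) applies to it. With $\bar G=\int G$, we obtain
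$$\int\chi''M=(\Pi_{yy}-\pi'(q)m_y)[\zeta'\chi]+f[\chi(F''(\tilde q)-\bar G\zeta)]+\mathfrak D[\chi G(\tilde q)].$$
Differentiating (3.4) gives $w_{1,yy}+qm_y=-\beta_x$. Hence
$$\Pi_{yy}-\pi'(q)m_y=-\bar G(\hat w_{yy}+qm_y)=\bar G\Big(\beta_x+\partial_y^2\int_0^x\beta\Big).$$
Together with (N2), this proves the first estimate. Tent functions give the second.

By choosing the moments of $G$ of orders $0,1,2$, we can arrange that $\Pi=v$ or that $\Pi=\hat w$. Under the last hypothesis, (3.5) shows that $|\Pi-M|\le C$ on $\widehat U$. By (3.6), $M$ is within $C$ of an affine function. We first subtract this function from $v$. We then construct $w$ and correct it by an infinitesimal rigid motion. ∎

Compression along a segment is measured by the *excess*
$$E(z,z')=\int_0^1\Big(\frac d{dt}v(z+t(z'-z))\Big)^2dt-(v(z')-v(z))^2\ \ge0.$$
It is unchanged when an affine function is added to $v$, and (3.1) divides it by $(a\ell)^2$. By (3.4),
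$$E(z,z')=-2(w(z')-w(z))\cdot(z'-z)-(v(z')-v(z))^2+O(\eta|z'-z|^2). \tag{3.7}$$

**Proposition 3.7.** *There are a universal constant $C$ and universal positive sequences $t_k,\epsilon_k\to0$ such that the body $U$ of every standard front has these properties.*

(i) *$E(z,z')\le C$ for all $z,z'\in U$ at heights $-1/3$ and $1/3$.*

(ii) *For every $k$ there are $z,z'\in U$ at heights $-t_k$ and $t_k$ with $E(z,z')\le\epsilon_kt_k^2$.*

*Proof.* Let $\rho>0$ be small, with $3\rho^{-8/5}$ an integer. The constants $C,C_1$ below do not depend on $\rho$.

*Children.* Fix $|y_0|\le1/2$. By the pigeonhole principle, there is an interval $(c-3\rho,c+3\rho)\subset(-1,1)$ with
$$|U\cap\{|q-c|<3\rho,\ |y-y_0|\le2\rho^{8/5}\}|\le C\rho^{13/5}.$$
By Lemma 3.1(ii), $U$ contains the body $U'$ of a connected front with range $(c-\rho,c+\rho)$ over $[y_0-\rho^{8/5},y_0+\rho^{8/5}]$. Lemma 3.4(i), rescaled, gives $\operatorname{wd}\widehat{U'}\le C\rho$. By Lemma 3.5, a change (3.1) with $\ell=\rho$ and $a=C_1\rho$ makes this front standard. We call $U'$ a *child* at $y_0$.

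*Excess passes to a child.* By Lemmas 3.4(ii) and 3.6, we may assume that $|v|+|w_1|\le C$ on $U$. Then (3.7) gives
$$0\le E(z,z')=2(y'-y)(w_2(z)-w_2(z'))+O(1)\qquad(z,z'\in U). \tag{3.8}$$
Let $z,z'$ be as in (i), and put $e=E(z,z')$ and $\tau=\frac29\rho^{8/5}$. Choose points $z=z_0,z_1,\dots,z_n=z'$ in $U$ whose heights increase in steps of $\tau$. For some $i$,
$$w_2(z_i)-w_2(z_{i+1})\ge\tfrac98\tau e-C.$$

Take a child at the mean height $y_0$ of $z_i$ and $z_{i+1}$. Choose points $\tilde z,\tilde z'$ in it at heights $y_0\mp\frac32\tau=y_0\mp\frac13\rho^{8/5}$. The inequality in (3.8) gives $w_2(\tilde z)\ge w_2(z_i)-C/\tau$ and $w_2(\tilde z')\le w_2(z_{i+1})+C/\tau$. Therefore
$$E(\tilde z,\tilde z')\ge\tfrac13\rho^{16/5}e-C.$$

*Iteration.* Fix $\rho$ so small that
$$2\rho^{8/5}\le C_1\rho<1,\qquad\tfrac14\rho^{16/5}>\max\{(C_1\rho^2)^2,\ (C_1\rho)^{33/10}\}.$$
Suppose that $e$ exceeds a large universal constant. Then $E(\tilde z,\tilde z')\ge\frac14\rho^{16/5}e$, and in the standard coordinates of the child this excess is at least $e$. So the step can be repeated indefinitely. In the original coordinates, the $k$-th descendant contains a pair with excess at least $(\frac14\rho^{16/5})^ke$.

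The $k$-th descendant lies in a parallelogram of width $2a_k$, where $a_k=(C_1\rho)^k$, and meets both of its horizontal sides. Its horizontal extent $h_k$ therefore satisfies $h_{k+1}\le2a_k+\rho^{8/5}(h_k+2a_k)$. By induction, $h_{k+1}\le8a_k$.

Since $v\in C^{1,13/20}$, the excess of the $k$-th pair is at most $C_v(C_1\rho)^{33k/10}$. For large $k$ this contradicts the choice of $\rho$, which proves (i).

For (ii), take successive children at height $0$ and apply (i) to each. We obtain $t_k=\frac13\rho^{8k/5}$ and $E\le C(C_1\rho^2)^{2k}\le C4^{-k}t_k^2$. ∎

## 4. Proof of Theorem 3

Suppose that the theorem is false. Then for every $\alpha\in[13/20,2/3)$ there is $v\in C^{1,\alpha}$ with $f\in\mathcal C^{-3/8}_{\rm loc}$ and $\mathfrak D\ne0$.

### 4.1. A blow-up with constant defect

**Proposition 4.1.** *There are functions $v_n$ with $q_n(0)=0$, and numbers $\eta_n\to0$, with the following properties. Let $U_n^h$ be the component of $\{|q_n|<4^h\}$ in $\mathbb R\times[-8^h,8^h]$ that contains $0$. Fix an integer $h\ge0$ and $K\ge1$.*

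- **(B1)** *$|U_n^0|=1$. For large $n$, the set $U_n^h$ is bounded and $|U_n^h|\le C_h$.*
- **(B2)** *$v_n$ is $\eta_n$-normalized on every set of area at most $1/\eta_n$.*
- **(B3)** *$\mathfrak D_n[\psi]-\int\psi\to0$, uniformly over $K$-test functions vanishing outside $U_n^h$.*

Here $q_n$ and $\mathfrak D_n$ denote $q$ and $\mathfrak D$ for $v_n$.

*Proof.* Fix a large $n$. Put $N=8^n$, $\delta=1/N$ and $\vartheta=\delta\log N$. Take a counterexample with $3\alpha-2=-\delta$.

Multiplying $v$ by a cutoff, we may assume that it has compact support; the new terms in $f$ lie in $\mathcal C^{\alpha-1}\subset\mathcal C^{-3/8}$. Choose smooth compactly supported $\chi,\phi$ with values in $[0,1]$ and $\mathfrak D[\chi(y)\phi(x)]\neq0$. Then $\mathfrak D[\chi(y)\phi(x+q/\sigma)]\ne0$ for large $\sigma$. After adding $\sigma x^2/2$ to $v$, we have
$$\mathfrak D[\chi(y)\phi(q/\sigma)]\ne0. \tag{4.1}$$

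**Step 1: an extremal test function.** Let $b_0$ be small, depending on $v$ and $n$. Call a triple $(b,\Lambda,\psi)$ *admissible* if:

- $0<b\le b_0$ and $\Lambda\ge b^{1/10}$;
- $\psi\not\equiv0$ has compact support, takes values in $[0,1]$, and is $1$-Lipschitz for $d_{\lambda,b}$, where $\lambda=(\Lambda b^2)^{1/3}$;
- $|\mathfrak D[\psi]|\ge\Lambda A(\psi)$.

Such triples exist by (4.1). We claim that $\Psi=\Lambda\,(b^6/A(\psi))^\delta$ is bounded on them. The constants in this claim may depend on $v$ and $n$.

Since $\lambda\ge b^{7/10}$, we have $|\psi(z)-\psi(z')|\le(|z-z'|/r)^{5/8}$ with $r=cb^{9/8}$. Let $M=\max\psi$. Applying (2.2) at scale $rM^{8/5}$ gives
$$b^{1/10}\le\Lambda\le CM^{1-8\delta/5}b^{-9\delta/8}.$$
Hence $M\ge cb^{2/5}$ and $A(\psi)\ge(rM^{8/5})^2\ge cb^4$. So $\Psi\le Cb^{7\delta/8}$, as claimed.

Choose an admissible $(b,\Lambda,\psi_0)$ with $(1+\delta)\Psi\ge\sup\Psi$. Changing the sign of $v$ if necessary, assume that $\mathfrak D[\psi_0]>0$. Replace $v$ by $v(x,by)/\lambda$, which divides $\mathfrak D$ by $\Lambda$. Now $\psi_0$ is a $1$-test function and $\mathfrak D[\psi_0]\ge A_0:=A(\psi_0)$.

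If $K\ge32$ and $\psi\ge0$ is a $K$-test function with $A(\psi)\le NA_0$, then
$$|\mathfrak D[\psi]|\le A(\psi)\max\{\tfrac12,\ (K^{13}A(\psi)/A_0)^\delta\}. \tag{4.2}$$
Indeed, suppose that $|\mathfrak D[\psi]|\ge tA(\psi)>0$ with $\frac12\le t\le K$. In the original variables, $(b/K^2,t\Lambda,\psi)$ is admissible. Extremality gives $t\le(K^{13}A(\psi)/A_0)^\delta$. This last number is less than $K$, so (4.2) follows.

**Step 2: the defect is almost constant.** In Steps 2 and 3, constants are universal. Let $\psi\ge0$ be a $2N^2$-test function with $A(\psi)\le A_0$. It is the average of the $N$ functions $\min\{1,(N\psi-i)_+\}$, $0\le i<N$. Applying (4.2) to each of them gives
$$\mathfrak D[\psi]\le\max\{\tfrac12,\ (N^{40}A(\psi)/A_0)^\delta\}\Big(\int\psi+\delta A(\psi)\Big). \tag{4.3}$$
Apply this to $\psi_0$, to $\psi$ and to $\psi_0-\psi$. For every $N^2$-test function with $0\le\psi\le\psi_0$, we obtain
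$$A_0-\int\psi_0\le C\vartheta A_0,\qquad\Big|\mathfrak D[\psi]-\int\psi\Big|\le C\vartheta A_0. \tag{4.4}$$
In particular, $Z=\{\psi_0>3/4\}$ has area at least $(1-C\vartheta)A_0$.

**Step 3: choice of a point.** For $j\ge2$, a *$j$-cell* is a component that meets $Z$ of one of the sets
$$\{|4^jq-i|<2,\ |8^jy-k|<2\},\qquad i,k\in\mathbb Z.$$
Each $j$-cell lies in $\{\psi_0>1/2\}$, and each point lies in at most $16$ of them.

Call a cell $U$ *bad* if $|\mathfrak D[\psi]-\int\psi|>\sqrt\vartheta\,|U|$ for some $N^2$-test function $\psi\ge0$ vanishing outside $U$. Add these functions over finitely many bad $j$-cells whose errors have the same sign, divide by $32$, and apply (4.4). This shows that the bad $j$-cells have total area at most $C\sqrt\vartheta A_0$. So all bad cells with $j\le n$ together cover an area at most $Cn\sqrt\vartheta A_0=o(A_0)$.

Let $L\ge100$, and call an $(n+1)$-cell *thin* if $|U|\le N^{-L}A_0$. Take a $CN$-Lipschitz partition of unity in the $(q,y)$-plane, compactly supported in the rectangles that define these cells. Pull it back and restrict it to components, obtaining functions $\phi_U$. Put $\psi=\frac12\sum_{U\text{ thin}}\phi_U$. The sum is finite by compactness, and $\psi\le\psi_0$.

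Apply (4.4) to $\psi$ and (4.3) to each $\phi_U$. For large $n$,
$$\int\psi-C\vartheta A_0\le\mathfrak D[\psi]\le(1-L\vartheta/2)\int\psi+8\delta A_0.$$
Thus $\int\psi\le CA_0/L$. Fix a universal $L$ so large that $|\{\psi=1/2\}|\le A_0/2$. Then some $z_0=(x_0,y_0)\in Z$ lies in an $(n+1)$-cell that is not thin, and in no bad $j$-cell with $j\le n$.

**Step 4: choice of a scale.** Let $U(j)$ be the component containing $z_0$ of
$$\{|q-q(z_0)|<4^{-j},\ |y-y_0|\le8^{-j}\}.$$
It lies in a $j$-cell, and every $j$-cell containing $z_0$ lies in $U(j-1)$. In particular, $|U(n)|\ge N^{-L}A_0$.

Let $j_*$ maximize $8^{2Lj}|U(j)|$ over $2\le j\le n$. Since $|U(j)|\le A_0$, we have $j_*\ge n/2$. Moreover, $|U(j_*-h)|\le8^{2Lh}|U(j_*)|$ for $h\le j_*-2$.

Define
$$v_n(x,y)=4^{j_*}a^{-1}\big(v(x_0+ax,\ y_0+8^{-j_*}y)-q(z_0)ax\big),$$
with $a>0$ chosen so that $|U_n^0|=1$. This change multiplies the defect by $4^{3j_*}8^{-2j_*}=1$. It takes $U(j_*-h)$ to $U_n^h$, which gives (B1).

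A $K$-test function for $v_n$ is an $NK$-test function for $v$. So (B3) holds, because the cells containing $z_0$ are not bad. Also, (4.2) gives (N1) on sets of area at most $N$.

For (N2), use the original Euclidean norm divided by $r_*=cb^{9/8}N^{-2}$. The two rescalings multiply $f$ by at most $(b/\lambda)^2\le b^{3/5}$. By (2.2), the constant in (N2) is at most $C_{v,n}b^{3/5-27/64}$, which is less than $\delta$ if $b_0$ is small. So (B2) holds with $\eta_n=\delta$. ∎

### 4.2. The blow-up is impossible

We pass to subsequences without comment. Let $q_n^h$ be the truncation with body $U_n^h$, and let $O_n$ be the hull of $U_n^1$.

**Step 1: limit densities.** By (B1) and Lemma 3.4(i), the hull of each $U^h_n$ has bounded width. So $v_n$ is $\eta_n$-normalized on it for large $n$. Lemma 3.4(ii) gives, for every $K$,
$$\operatorname{wd}(O_n\cap\{|q_n|\ge k\})\le C_Ke^{-Kk},\qquad\lim_{h\to\infty}\limsup_{n\to\infty}\operatorname{wd}(O_n\cap\{|q_n^h|\ge4^h-1\})=0. \tag{4.5}$$
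Hence (B3) also holds for test functions vanishing outside $O_n$. Indeed, multiply such a function by a cutoff in $q_n^h$ that equals $1$ where $|q_n^h|\le4^h-1$, and apply (N1) to the remainder.

Consider truncations $\tilde q_n$ with fixed $I$ and $J$, whose bodies lie in $O_n$, or in $U_n^h$ for a fixed $h$. For $G\in C_c^\infty(I)$, the functions $\int G(\tilde q_n)\,dx$ are bounded and have second differences $O(\tau)$. They are therefore locally equicontinuous. Passing to the limit in (3.2), we find $P\ge0$ on $I\times J^\circ$ with
$$\int G(\tilde q_n)\,dx\to\int G(c)P(c,y)\,dc\ \ \text{locally uniformly in }y,\qquad P_{yy}=P_{ccc}. \tag{4.6}$$
The operator $\partial_y^2-\partial_c^3$ is semi-elliptic, hence hypoelliptic [Hö, §11.1]. So $P$ is smooth. We write $P^h$ for the density obtained from $q_n^h$.

**Step 2: there are no ridges.** *Let $B_n\subset O_n$ be a union of components of $\{q_n>c_0\}$ in a fixed strip $\mathbb R\times J$. For every $c_1>c_0$, we have $|(B_n\cap\{q_n>c_1\})_y|\to0$ locally uniformly in $J^\circ$.*

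By (4.5) and (4.6), the sets $B_n$ give a density $P$ on $(c_0,\infty)\times J^\circ$ with all exponential moments finite. Choose $0\le\chi\in C_c^\infty(J^\circ)$ that is positive on a prescribed compact interval and satisfies $\chi''\ge-M\chi$ for some $M$. A rescaling of $\exp(-1/(1-y^2))$ will do.

Let $\Phi(c)=(c-c')_+^5e^{kc}$, with $c'>c_0$ and $k^3>M$. Then $\Phi'''\ge k^3\Phi$, so
$$0=\iint(\chi''\Phi+\chi\Phi''')P\ge(k^3-M)\iint\chi\Phi P.$$
Hence $P=0$, and the claim follows.

**Step 3: thin fronts are everywhere.** *Let $|y_n|\le2$, and let $S_n\subset(O_n)_{y_n}$ have measure at least $\sigma>0$. There are $h$ and $C$ such that, for each small $\ell$ and all large $n$, some connected front with body $W_n\subset U_n^h$ has these properties:*

- *it is defined over $J_n=[y_n-\ell^{8/5},y_n+\ell^{8/5}]$;*
- *its range $(c_n-\ell,c_n+\ell)$ lies between two values of $q_n(\cdot,y_n)$ on $S_n$;*
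- *$(W_n)_{y_n}$ meets the convex hull of $S_n$;*
- *a change (3.1) with $a=C\ell$ makes it standard.*

*If $|q_n^1(\cdot,y_n)|\le2$ on $S_n$, we can take $h=1$.*

By (4.5), after discarding at most half of $S_n$, we may assume that $|q_n^h|\le4^h-1$ on it. Since $P^h$ is locally bounded, there are $\ell'\in(0,1)$ and levels $c_n$ such that each of the inequalities $q_n\ge c_n+2\ell'$ and $q_n\le c_n-2\ell'$ holds on a part of $S_n$ of measure at least $\sigma/8$.

Apply Lemma 3.3, rescaled by $\ell'$, with $k=1$ and $\tau=(\ell/\ell')^{8/5}$. Outside a set of measure $C_h\tau$, every point of the first part is joined to both sides of $\mathbb R\times J_n$ within $\{q_n^h>c_n+\ell'\}$. The same holds for the second part and $\{q_n^h<c_n-\ell'\}$. So for small $\ell$, a high path and a low path cross the strip through points of $S_n\times\{y_n\}$.

By Lemma 3.1(ii), some component $W_n$ of $\{|q_n^h-c_n|<\ell\}$ in this strip has a truncation taking different constant values on the two paths. In particular, $W_n$ meets the segment between the two chosen points, and it meets the top line between the ends of the paths. Being connected and disjoint from the paths, it cannot meet the top line elsewhere. So its truncation is a front.

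Finally, by (4.6), the set $\{|q_n^h-c_n|<3\ell,\ |y-y_n|\le2\ell^{8/5}\}$ has area at most $C\ell^{13/5}$ for large $n$. Lemmas 3.4(i) and 3.5 give the last property.

**Step 4: compactness on a rectangle.** Since $|U_n^0|=1$, the density $P^1$ does not vanish identically on $[-1,1]^2$. So for some $|\bar y|\le1$, the sets $S_n=\{x:|q_n^1(x,\bar y)|\le2\}$ have measure bounded below. Fix fronts for these sets as in Step 3, with bodies $W_n^0\subset U_n^1$.

After translations and shears, $\bar y=0$ and the sets $W_n^0$ are uniformly bounded. Let $J_0=[-\tau_0,\tau_0]$ be their interval. Over $J_0$, the hull of $U_n^h$ contains $W^0_n$ and has bounded width. So it too is uniformly bounded there, for each $h\ge1$.

Consequently, a front from Step 3 with $J_n\subset J_0$ lies in a parallelogram of width $C\ell$ whose slope is bounded independently of $n$. There is thus $\tau>0$, depending on $\ell$ but not on $n$, such that
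$$\operatorname{dist}(x,\operatorname{conv}S_n)\le C\ell\qquad\text{for }(x,y)\in W_n,\ |y-y_n|\le\tau. \tag{4.7}$$
We call a path in $W_n$ that crosses this shorter strip a *barrier*.

Take barriers for the leftmost and rightmost thirds of $S_n$. They lie in $U_n^1$, so $O_n$ contains a fixed rectangle $Q=[x_-,x_+]\times[-\tau_1,\tau_1]$. We take $\tau_1\le\tau_0/4$.

Apply Lemma 3.6 to $W_n^0$, on a square containing $Q$. Integrating $q_n$ and $q_n^2$ along horizontal lines and using (4.5), we may assume that $v_n$ and $w_{n,1}$ are bounded on $Q\cup W_n^0$.

Choose $z_n^\pm\in W_n^0$ at heights $\pm\tau_0/3$. Proposition 3.7(i) and (3.7) bound $w_{n,2}(z_n^-)-w_{n,2}(z_n^+)$. Since $E\ge0$, (3.7) also gives
$$w_{n,2}(z_n^+)-C\le w_{n,2}\le w_{n,2}(z_n^-)+C\quad\text{on }Q.$$
After subtracting constants, $w_n$ is therefore bounded on $Q$.

By (3.7), $|v_n(z)-v_n(z')|^2\le C|z-z'|$ on $Q$. By (3.4), $m_n^2=2\beta_n-2\partial_yw_{n,2}$. Hence $v_n\to v$ uniformly and $m_n\rightharpoonup m=v_y$ in $L^2(Q)$. From here on, $v,q,m$ refer to the limit.

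**Step 5: the limit slope is monotone.** Let $y_n\to y\in(-\tau_1,\tau_1)$. Let $\nu=dx\otimes\nu_x$ be a Young measure of $q_n(\cdot,y_n)$ on $(x_-,x_+)$. We claim that $\operatorname{supp}\nu$ contains no three points $(x_i,c_i)$ with
$$x_1<x_2<x_3,\qquad c_2>\max\{c_1,c_3\}.$$

Otherwise, choose $c_0$ strictly between $\max\{c_1,c_3\}$ and $c_2$. Apply Step 3 to the sets where $(x,q_n(x,y_n))$ is close to $(x_1,c_1)$, and to those where it is close to $(x_3,c_3)$. We obtain barriers near $x_1$ and $x_3$ on which $q_n<c_0$. In a short strip around height $y$, the components of $\{q_n>c_0\}$ that come near $x=x_2$ are trapped between these barriers, so they lie in $O_n$. Step 2 then contradicts $(x_2,c_2)\in\operatorname{supp}\nu$.

It follows that $\nu_x$ is a Dirac mass for almost every $x$. If not, some level would have points of $\operatorname{supp}\nu$ both above and below it at three different values of $x$, giving a forbidden triple.

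By (4.5) and the convergence of $v_n$, we get $q_n(\cdot,y_n)\to q(\cdot,y)=v_x(\cdot,y)$ in $L^2$. Since $y_n$ was arbitrary, this convergence is locally uniform in $y$, and $y\mapsto q(\cdot,y)\in L^2$ is continuous. On a set of full measure in each slice,
$$q(x_2,y)\le\max\{q(x_1,y),q(x_3,y)\}\qquad\text{for }x_1<x_2<x_3. \tag{4.8}$$
Moreover, the level sets of $q(\cdot,y)$ are null, by (4.5) and the smoothness of the $P^h$.

In particular, $q(\cdot,0)$ is not constant. After a reflection, namely (3.1) with $a=-1$ and $\ell=1$, its mean over some interior interval exceeds its mean over an interval further left. This remains true for small $|y|$. By (4.8), $q(\cdot,y)$ is nondecreasing to the right of both intervals. Shrinking $Q$, we may assume that $q$ is strictly increasing in $x$.

**Step 6: the limit is smooth somewhere.** Choose interior continuity points $x_1<x_2<x_3<x_4$ of $q(\cdot,0)$. Choose $I\Subset(q(x_2,0),q(x_3,0))$ such that $q(\cdot,0)\in I$ on a set of positive measure. For small $|y|$, we have $q<\inf I$ when $x<x_2$, and $q>\sup I$ when $x>x_3$.

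Take a barrier near $x_1$ on which $q_n<\inf I$, and one near $x_4$ on which $q_n>\sup I$. On a short strip, define $\tilde q_n$ as follows:

- it is $\inf I$ at points that the first barrier separates from $x=+\infty$;
- it is $\sup I$ at points that the second barrier separates from $x=-\infty$;
- elsewhere it is $q_n$ clamped to $\bar I$.

This is a front with body in $Q$. We shrink $Q$ to this strip.

In (3.5) we now have $\pi(q_n)-\varrho_n\to\pi(q)-F(q)$ in $L^1(x_-,x_+)$, uniformly in $y$. The functions $M_n$ are bounded, and by (3.6) they are asymptotically equicontinuous. Taking $\Pi=\hat w$, we see that $w_{n,1}$ converges locally uniformly to a continuous function $w_1$.

For general $G$, we obtain $M_n\to\int G(c)V(c,\cdot)\,dc$, where $\Xi=\frac12c^2x-cv-w_1$ and
$$V(c,y)=\Xi(c,x_-,y)+\tfrac12\int_{x_-}^{x_+}(c-q)_+^2\,dx.$$
The function $X=V_{cc}$ is the generalized inverse of $q(\cdot,y)$, and
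$$V=\Xi(c,X,y),\qquad V_c=cX-v(X,y). \tag{4.9}$$
By (3.6) and Step 1,
$$\iint\chi''GV\,dc\,dy=\iint\chi\,G(q)\,dx\,dy,\qquad\text{that is,}\qquad V_{yy}=V_{ccc}.$$
So $V$ is smooth. By the choice of $I$, we have $X_c=V_{ccc}>0$ somewhere. By (4.9), there is a rectangle on which $v$ and $w_1$ are smooth and $V_{ccc}(q,y)$ has a positive lower bound.

Since $\Xi_x=\Xi_{xy}=0$ where $q=c$, on this rectangle
$$-(w_{1,yy}+qm_y)=\Xi_{yy}\big|_{c=q}=V_{yy}(q,y)=V_{ccc}(q,y). \tag{4.10}$$

**Step 7: the limit is compressed.** Let $w_2$ be the weak-$*$ limit of $w_{n,2}$. Since $q_n$ converges strongly and $m_n$ weakly in $L^2$, (3.4) gives
$$w_{1,x}=-\tfrac12q^2,\qquad w_{1,y}+w_{2,x}=-qm,\qquad\mathcal R:=-2w_{2,y}-m^2\ge0.$$
Thus $w_2$ is locally a smooth function plus a $BV$ function of $y$. By (4.10),
$$\partial_x\mathcal R=2(w_{1,yy}+qm_y)=-2V_{ccc}(q,y)<0.$$
Hence $\mathcal R\ge r_0$ on a smaller open rectangle $Q'$, for some $r_0>0$.

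Let $z_n\to z=(x,y)\in Q'$ and $z_n'\to z'=(x',y')\in Q'$, with $y<y'$. Apply (3.7) and $E\ge0$ to $z_n$ and the points of the disc of radius $t$ centered at $z+(0,2t)$. Divide by the difference of heights, average over the disc, and let $n\to\infty$ and then $t\to0$. This gives $\liminf w_{n,2}(z_n)\ge w_2(x,y+)$. In the same way, $\limsup w_{n,2}(z_n')\le w_2(x',y'-)$.

Now integrate $-2\operatorname{sym}\nabla w=\nabla v\otimes\nabla v+\mathcal R\,dy\otimes dy$ along the open segment $(z,z')$. With (3.7) and Jensen's inequality, we obtain
$$\liminf_{n\to\infty}E_n(z_n,z_n')\ge r_0(y'-y)^2. \tag{4.11}$$

On the other hand, apply Step 3 to a short horizontal interval at the center $(\bar x,\bar y)$ of $Q'$, with a fixed small $\ell$. For each $k$, Proposition 3.7(ii) gives $z_n,z_n'\in W_n$ at heights $\bar y\mp\ell^{8/5}t_k$ with
$$E_n(z_n,z_n')\le C\ell^4\epsilon_kt_k^2.$$
By (4.7), these points stay in a compact subset of $Q'$ when $k$ is large. Then (4.11) gives $4r_0\ell^{16/5}\le C\ell^4\epsilon_k$, which is false for large $k$. This contradiction proves Theorem 3. ∎

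## 5. The graph of $v$ as a surface of bounded extrinsic curvature

This section follows [P, §§2–3], with Theorem 3 in place of the assumption $\alpha>2/3$. The perturbation of $\nabla v$ is due to Kirchheim [K].

**Proposition 5.1.** *Let $v$ be as in Theorem 3, and put $Y^t=\nabla v+t(-y,x)$. If $U\Subset\Omega$ is open and $\phi\in C_c^\infty(\mathbb R^2\setminus Y^t(\partial U))$, then*
$$\int\phi(p)\deg(Y^t,U,p)\,dp=(f+t^2)[1_U\,\phi(Y^t)].$$

*Proof.* The formula is classical for $v_\varepsilon$, since $\det\nabla Y^t_\varepsilon=\det\nabla^2v_\varepsilon+t^2$. For small $\varepsilon$, we may replace $1_U$ by a fixed smooth cutoff. Write
$$\phi(Y_\varepsilon^t)=\int\hat\phi(k)\,e^{ik\cdot\nabla v_\varepsilon}e^{itk\cdot(-y,x)}\,dk$$
and apply Theorem 3 for each $k$. The divergence formula for $\mu_\phi$ gives bounds that are polynomial in $k$ and uniform in $\varepsilon$. Dominated convergence completes the proof. ∎

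We use three facts about surfaces of bounded extrinsic curvature. A point is *regular* if its normal is attained nowhere else nearby.

- A regular point at which the Gauss map has positive index is elliptic [Po, p. 594].
- Almost every normal is attained only finitely often [Po, p. 590, Theorem 3].
- If there is an elliptic point, the positive curvature is nonzero [Po, p. 600, Theorem 12].

**Proposition 5.2.** *Let $v$ be as in Theorem 3, with $f\ge0$, and let $B\Subset\Omega$ be a disc. The graph of $v$ over $B$ has bounded extrinsic curvature and nonnegative curvature. If $f(B)>0$, its positive curvature is nonzero.*

*Proof.* For $t\ne0$, Proposition 5.1 shows that $\deg(Y^t,U,\cdot)\ge1$ on $Y^t(U)\setminus Y^t(\partial U)$. By stability of the degree, the same holds for $t=0$.

If $U$ is smooth, then $|\nabla v(\partial U)|=0$ because $\alpha>1/2$. Letting $\phi$ increase to $1$ off this set, we get $|\nabla v(U)|\le f(U)$. Disjoint compact sets $F_i\subset B$ have disjoint smooth neighborhoods in $B$, so
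$$\textstyle\sum_i|\nabla v(F_i)|\le f(B).$$
By exhaustion, this also holds for relatively closed sets. The Gauss map is $\nabla v$ followed by an area-decreasing diffeomorphism onto a hemisphere, so the extrinsic curvature is bounded.

At a regular point, the index is the local degree of $\nabla v$, which is at least $1$. So every regular point is elliptic, and the curvature is nonnegative.

Finally, $\int\deg(\nabla v,B,p)\,dp=f(B)$; this holds for all $\alpha>1/2$ when $f\ge0$ [P, Proposition 2.3]. If $f(B)>0$, then $|\nabla v(B)|>0$, so some normal is attained a finite, nonzero number of times. This gives a regular point, and hence an elliptic one. ∎

## 6. Isometric immersions of surfaces of nonnegative curvature

### 6.1. The Gauss equation

Let $u\in C^{1,\alpha}$ be an isometric immersion of a metric $g\in C^{1,5/8}$. Locally, after a rigid motion, $u\circ\xi(z)=(z,v(z))$, where $v\in C^{1,\alpha}$ and $\xi$ is an orientation-preserving $C^{1,\alpha}$ diffeomorphism. Define $\mathcal K$ by
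$$\mathcal K\,dx\wedge dy=-d(\xi^*\omega).$$
Since $\xi^*\omega\in C^{0,5/8}$, we have $\mathcal K\in\mathcal C^{-3/8}_{\rm loc}$. By a change of variables, $\mathcal K$ is nonnegative, or nonzero, exactly when $\kappa_g$ is so on the corresponding set.

**Proposition 6.1.** *If $\alpha>\alpha_0$, then $v$ satisfies the hypotheses of Theorem 3, and*
$$\mathcal Det\,D^2v=(1+|\nabla v|^2)^{3/2}\mathcal K.$$

*Proof.* We use Cartan's equations, as in [NN]. Pull back $\theta^i$ and $\omega$ by $\xi$, keeping their names. Then (1.1) holds in the sense of distributions.

Write $d(u\circ\xi)=e_1\theta^1+e_2\theta^2$, where $e_1,e_2\in C^{0,5/8}$ are orthonormal. Apply $d$ and take scalar products with $e_1$ and $e_2$. All products are defined, because $5/8>1/2$. We find that $e_2\cdot de_1$ also solves (1.1), so $\omega=e_2\cdot de_1$.

Project a mollification of $e_1$ onto the tangent planes of the graph of $v_\varepsilon$, normalize it, and complete it to an oriented frame. These smooth frames converge to $(e_1,e_2)$ in $C^{0,\gamma}$ for $1/2<\gamma<5/8$. The classical Gauss equation reads
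$$-d(e_2^\varepsilon\cdot de_1^\varepsilon)=\phi(\nabla v_\varepsilon)\det\nabla^2v_\varepsilon\,dx\wedge dy,\qquad\phi(p)=(1+|p|^2)^{-3/2}.$$
In the limit, $\mu_\phi=\mathcal K$. Lemma 2.1(i) gives $f\in\mathcal C^{-3/8}_{\rm loc}$, and Theorem 3 gives $\mathcal K=\phi(\nabla v)f$. ∎

### 6.2. Proofs of Theorem 1 and Corollary 2

We may lower $\alpha$ so that $\alpha_0<\alpha<2/3$. By Propositions 6.1 and 5.2, every point of $u(\Omega)$ has a neighborhood of bounded extrinsic curvature and nonnegative curvature. Finitely many of these cover $\overline{S'}$. If $\kappa_g\neq0$, then $f(B)>0$ in some graph chart, and the positive curvature there is nonzero. This proves Theorem 1.

A complete surface of bounded extrinsic curvature, whose curvature is nonnegative and nonzero, is a closed or an unbounded convex surface [Po, p. 615, Theorem 2]. As noted in [P], the bound is needed only on compact parts. Isometric closed convex surfaces are congruent [Po, p. 167, Theorem 1]. Corollary 2 follows. ∎
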